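# Abnormal waves and the sharp multiplier threshold for sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the sharp Mihlin–Hörmander threshold of a sub-Laplacian on a Carnot group can exceed half the topological dimension. We determine the threshold, and the sharp $L^1$ loss for the wave equation, on the five-dimensional Cartan group and on all free two-step groups. We also show that on generic two-step groups, in a wide range of dimensions, the threshold is asymptotic to half the homogeneous dimension.

## 1. Introduction

Let $L=-\sum X_i^2$ be a homogeneous sub-Laplacian on a Carnot group of topological dimension $d$ and homogeneous dimension $Q$. Fix a nonzero $\chi_0\in C_c^\infty(0,\infty)$. The *multiplier threshold* $\varsigma$ is the infimum of the $s$ such that
$$\|F(L)\|_{p\to p}\le C_p\sup_{r>0}\|\chi_0F(r\,\cdot)\|_{H^s}\qquad\text{for all }F\text{ and all }1<p<\infty .$$
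The *wave threshold* $\varsigma_w$ is the infimum of the $s$ such that
$$\|\chi(L)e^{iT\sqrt L}\|_{1\to1}\le C_\chi T^s\qquad\text{for all }\chi\in C_c^\infty(0,\infty),\ T\ge1 .$$
On $\mathbb R^d$ one has $\varsigma=d/2$ and $\varsigma_w=(d-1)/2$.

### Known results

Christ [C] and Mauceri–Meda [MaMe] proved $\varsigma\le Q/2$. Hebisch [Heb] and Müller–Stein [MS94] discovered that $\varsigma=d/2$ on Heisenberg groups. The same equality is now known for:

- Métivier groups [Heb] and Heisenberg–Reiter groups [M15];
- the free group $N_{3,2}$ [MM13];
- two-step groups with $d\le7$ or with second layer of dimension at most two [MM14];
- the Engel group [HY].

In step two, $d/2\le\varsigma<Q/2$ [MM16]. In any step, $\varsigma\ge d/2$ and $\varsigma_w\ge(d-1)/2$ [MMN]. Whether $\varsigma=d/2$ always holds has remained open, even in step two; see the introductions of [MM24, HY].

The equality $\varsigma_w=(d-1)/2$ is known on groups of Heisenberg type [MS99, MSe] and on Métivier groups [MM24]. It was suggested in [MM24] that it might hold whenever $\varsigma=d/2$.

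### New results

We answer both questions negatively.

**Theorem 1.** On the Cartan group, the free group of step three on two generators ($d=5$, $Q=10$), one has $\varsigma=\varsigma_w=3$.

By [MM14, HY], five is the least dimension of a Carnot group with $\varsigma>d/2$.

**Theorem 2.** Let $N_{m,2}$ be the free two-step group on $m\ge3$ generators, so that $d=m(m+1)/2$ and $Q=m^2$. Put $j=\max(1,\lfloor m/4\rfloor)$. Then
$$\varsigma=\varsigma_w=\frac{d+1+j(2m-4j-3)}2 .$$

| $m$ | 3 | 4 | 5 | 6 | 7 | 8 | $m\to\infty$ |
|---|---|---|---|---|---|---|---|
| $d/2$ | 3 | 5 | 7.5 | 10.5 | 14 | 18 | $\sim m^2/4$ |
| $\varsigma=\varsigma_w$ | 3 | 6 | 9.5 | 13.5 | 18 | 23.5 | $\sim 3m^2/8$ |
| $Q/2$ | 4.5 | 8 | 12.5 | 18 | 24.5 | 32 | $m^2/2$ |

For $m=3$ the value of $\varsigma$ was known, and the new fact is $\varsigma_w=3>(d-1)/2$. In both theorems the multiplier condition with $s>\varsigma$ also gives weak type $(1,1)$. We make no claim at $s=\varsigma$.

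A two-step group with layers of dimensions $m$ and $k$ is specified by a $k$-dimensional subspace $W\subset\mathfrak{so}(m)$.

**Theorem 3.** Let $2m\le k\le m(m-1)/2$. For $W$ in a nonempty Zariski-open subset of the Grassmannian, every homogeneous sub-Laplacian on the corresponding group satisfies
$$\varsigma\ge\varsigma_w\ge\frac Q2-\frac{5m}2-\frac{k^2}{(m-1)^2}.$$

If $k/m\to\infty$ and $k/m^2\to0$, then generically $\varsigma\sim Q/2\sim d$. Thus the Christ–Mauceri–Meda theorem is asymptotically sharp in this range.

### The mechanism

Melrose [Me] and Letrouit [L] proved that singularities of subelliptic waves travel only along null bicharacteristics and abnormal extremals, the latter at speed at most one. Colin de Verdière and Letrouit [CL] constructed slow waves along a Martinet abnormal curve. Our lower bounds come from such slow waves. When the abnormal curve depends on the direction of the vertical frequency, these waves can disperse more strongly than the waves following normal geodesics.

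We use Mehler's formula and stationary phase as in [MM16], and wave packets in the spirit of [SSS]. The dyadic decomposition and the removal of a distant potential well in §3.2 have counterparts in [HY].

## 2. Conventions and standard facts

Throughout, $T$ is large and $\varepsilon>0$ is arbitrarily small. We write $A\lessapprox B$ for $A\le C_\varepsilon T^{C\varepsilon}B$, with $C$ independent of $\varepsilon$. *Negligible* means $O(T^{-N})$ for every $N$.

Let $K_F$ be the convolution kernel of $F(L)$, so that $\|F(L)\|_{1\to1}=\|K_F\|_1$. We use the following facts. In the last two, $F$ is supported in a fixed compact interval of $(0,\infty)$, whose choice is immaterial by dilation.

- **(F1)** If $F$ is Schwartz, so is $K_F$ [Hu].
- **(F2)** $\int(1+|g|)^N|K_F(g)|\,dg\lesssim\|F\|_{H^s}$ for $s>N+Q/2$, where $|g|$ is a homogeneous norm [C, MaMe].
- **(F3)** If $\|K_F\|_1\lesssim\|F\|_{H^s}$ for all $s>s_0$, where $s_0>1/2$, then $\varsigma\le s_0$, with weak type $(1,1)$ for $s>s_0$ [M12, Theorem 4.6].

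Call such an $F$ *$T$-smooth* if $\|F^{(N)}\|_2\le C_NT^N$ for all $N\ge0$. By (F2), its kernel is negligible in $L^1$ outside the ball $\mathcal B=\{|g|\le T^{1+\varepsilon}\}$.

Write $F_T(\sigma)=\chi(\sigma)e^{iT\sqrt\sigma}$ and $K_T=K_{F_T}$. If $\tilde\chi=1$ on $\operatorname{supp}\chi$, then $K_T=F_T(L)K_{\tilde\chi}$. Hence $\|K_T\|_p\lesssim T^s$ for $s>\varsigma$ and $1<p<\infty$. Applying Hölder's inequality on $\mathcal B$ and letting $p\to1$ gives
$$\varsigma_w\le\varsigma. \tag{2.1}$$
It therefore suffices to bound $\varsigma_w$ from below and $\varsigma$ from above.

## 3. The Cartan group

Use coordinates $(x,u,w)\in\mathbb R^2\times\mathbb R\times\mathbb R^2$ in which
$$X_1=\partial_{x_1}-x_2\big(\tfrac12\partial_u+\tfrac13x\cdot\partial_w\big),\qquad X_2=\partial_{x_2}+x_1\big(\tfrac12\partial_u+\tfrac13x\cdot\partial_w\big).$$
Take the Fourier transform in $(u,w)$, with dual variables $(\beta,\lambda)$. Then $L$ becomes the magnetic Laplacian $L_{\beta,\lambda}$ on $\mathbb R^2$ with field $\beta+\lambda\cdot x$, in the radial gauge. The kernel $K_F$ becomes $K_F^{\beta,\lambda}(x)=F(L_{\beta,\lambda})(x,0)$.

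Put $r=|\lambda|$, $y=\lambda\cdot x/r$ and $y'=\det(\lambda,x)/r$. Changing to the gauge $(\beta y+ry^2/2)\,dy'$ and taking the Fourier transform in $y'$ gives
$$K_F^{\beta,\lambda}(x)=\frac{e^{iy'(\beta y/2+ry^2/6)}}{2\pi}\int e^{i\xi y'}F(H)(y,0)\,d\xi, \tag{3.1}$$
where
$$H=-\partial_y^2+P(y)^2,\qquad P(y)=\xi+\beta y+ry^2/2.$$

### 3.1. Proof that $\varsigma_w\ge3$

The lowest eigenvalue $\Lambda(\xi)$ of $-\partial_y^2+(\xi+y^2/2)^2$ is simple and tends to infinity as $|\xi|\to\infty$. It has a unique minimum point $\xi_0$, which is nondegenerate [Hel]. By scaling, the lowest eigenvalue of $-\partial_y^2+(\xi+ry^2/2)^2$ is $\Omega^2$, where
$$\Omega(r,\xi)=r^{1/3}\Lambda(r^{-1/3}\xi)^{1/2}.$$
Let $\psi_{r,\xi}>0$ be the normalized ground state.

Choose $\chi\ge0$, positive at $\Lambda(\xi_0)$ and with small support. For $r$ near $1$, only the ground state then contributes to $F_T(H)$. Put $s=\lambda\cdot x$ and $q(\beta,s)=(3\beta^2+3\beta s+s^2)/6$. Completing the square in $P$ and translating $\xi$ turns (3.1) into
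$$K_T^{\beta,\lambda}(x)=\frac{e^{iy'q/r}}{2\pi}\int e^{i(y'\xi+T\Omega)}\chi(\Omega^2)\,\psi_{r,\xi}\Big(\frac{\beta+s}r\Big)\psi_{r,\xi}\Big(\frac\beta r\Big)\,d\xi .$$
The integrand is supported near $\xi_0$, where $\partial_\xi^2\Omega>0$.

Fix $x$ with $|x|=vT$ and $v\in[v_0,2v_0]$, where $v_0>0$ is small. Then $(\beta,s,\tilde r)$, with $\tilde r=\det(\lambda,x)/|x|$, are *linear* coordinates on $(\beta,\lambda)$-space. Near $(0,0,1)$ we have $r=\tilde r+O(T^{-2})$ and $y'=vT+O(T^{-1})$.

Let $\phi(r,v)$ be the critical value of $\xi\mapsto v\xi+\Omega(r,\xi)$. Stationary phase gives
$$K_T^{\beta,\lambda}(x)=e^{i\pi/4}T^{-1/2}e^{iT\Phi}\big(a+O(T^{-1})\big),\qquad \Phi=\phi(\tilde r,v)+v\,q(\beta,s)/\tilde r,$$
with $a$ positive and bounded below.

The form $q$ is definite and $\phi(r,0)=r^{1/3}\Lambda(\xi_0)^{1/2}$. So, for $v_0$ small, $\Phi$ has nondegenerate Hessian in $(\beta,s,\tilde r)$ at $(0,0,1)$. If $h\ge0$ is a bump function with small support there, the Fourier transform of $he^{iT\Phi}$ is $O(T^{-3/2})$ uniformly. By Parseval's identity,
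$$T^{-1/2}\lesssim\Big|\int K_T^{\beta,\lambda}(x)\,he^{-iT\Phi}\,d\beta\,ds\,d\tilde r\Big|\lesssim T^{-3/2}\,\|K_T(x,\cdot,\cdot)\|_1 .$$
Here we used that the $L^1$ norm of an inverse Fourier transform is unchanged by a linear change of the frequency variables. The admissible $x$ fill a set of area $\approx T^2$. Hence $\|K_T\|_1\gtrsim T^3$. ∎

With (2.1), this already shows that $\varsigma>d/2$.

### 3.2. Proof that $\varsigma\le3$

By a Littlewood–Paley decomposition of $F$ and (F3), it suffices to prove $\|K_F\|_{L^1(\mathcal B)}\lessapprox T^3$ for $T$-smooth $F$. Note that $|\mathcal B|\lessapprox T^{10}$.

**Step 1: $L^2$ bounds.** Let
$$I(\beta,\lambda)=\int|K_F^{\beta,\lambda}(x)|^2dx=|F|^2(L_{\beta,\lambda})(0,0).$$
Scaling gives $I(s^2\beta,s^3\lambda)=s^2|F|^2(s^2L_{\beta,\lambda})(0,0)$. Also $\int_1^2|F(s^2\sigma)|^2ds\lesssim e^{-\sigma}$ and $e^{-L_{\beta,\lambda}}(0,0)\lesssim1$. Averaging in $s$ therefore yields
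$$\int_{|\beta|\le b,\ |\lambda|\le R}I\,d\beta\,d\lambda\lesssim bR^2. \tag{3.2}$$

The fields $\partial_u,\partial_w$ commute with $L$, and $K_F$ is the image of the heat kernel under $(e^\sigma F)(L)$. So the frequencies $|\beta|+r\ge T^\varepsilon$ are negligible in $L^2$. By (3.2) and Cauchy–Schwarz on $\mathcal B$, we may also discard $r\lesssim T^{-6}$.

Split the rest smoothly into $O(\log^2T)$ dyadic pieces. On each piece $r\approx R$, and either $|\beta|\lesssim b=R^{1/2}$ or $|\beta|\approx b>R^{1/2}$. A piece with $b\le1/T$ has squared $L^2$ norm $O(T^{-5})$, so it contributes $\lessapprox T^{5/2}$. Fix a piece with $1/T\le b\lesssim T^\varepsilon$.

**Step 2: localization in $y$.** The operator $H$ is the image of the Engel sub-Laplacian in a unitary representation. So $A=e^{-H}$ has kernel
$$A(y,\tilde y)=\alpha\big(y-\tilde y,P(y),P'(y),r\big), \tag{3.3}$$
where $\alpha\in\mathcal S(\mathbb R^4)$ is a partial Fourier transform of the Engel heat kernel.

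Write $F(H)=A\,G(A)\,A$, where $G$ is $T$-smooth. Since $\|A(\cdot,0)\|_2$ decays rapidly in $\xi=P(0)$, we may cut off (3.1) smoothly to $|\xi|\lesssim T^\varepsilon$.

Set $Y=T^{4\varepsilon}/b$ if $R\ge T^{-3\varepsilon}b^2$, and $Y=T^{2\varepsilon}/b$ otherwise. Then $Y\gtrsim T^\varepsilon$ and
$$|P(y)|\ge T^\varepsilon\qquad\text{for }Y/2\le|y|\le2Y.$$
Indeed, the quadratic term of $P$ dominates in the first case, and the linear term in the second.

Let $\Pi=\mathbf 1_{[-Y,Y]}$. By (3.3) and Schur's test, $[\Pi,A]$ is negligible, and so is $(1-\Pi)A(\cdot,0)$. Write $G(A)=\frac1{2\pi}\int\hat G(t)e^{itA}dt$. By Duhamel's formula, we may replace $F(H)(y,0)$ in (3.1) by
$$\big[A\Pi\,G(\Pi A\Pi)\,\Pi A\big](y,0),$$
and then cut off smoothly to $|y|\le3Y$. All errors are negligible pointwise. Call the modified piece $f(\beta,r,y,y')$.

**Step 3: localization in $(u,w)$.** Say that a derivative *costs* $M$ if each application multiplies the bound for $f$, initially a fixed power of $T$, by $\lessapprox M$.

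For $|y|\lesssim Y$, the derivatives $\partial_\beta,\partial_r,\partial_y$ of (3.3) cost $Y,Y^2,1$. By Duhamel's formula, each parameter derivative of $G(\Pi A\Pi)$ costs an additional factor $T$. Taking into account the exponentials in (3.1) and $|y'|\lessapprox T$, we find that on $f$
$$\partial_\beta,\ \partial_r,\ \partial_y,\ \partial_{y'}\qquad\text{cost}\qquad T/b,\ \ T/R,\ \ Tb,\ \ 1 .$$
At fixed $x$, the angular derivative in $\lambda$ is $y'\partial_y-y\partial_{y'}$. It costs $T^2b$, so $\partial_\lambda$ costs $T^2b/R$.

Integration by parts shows that the inverse Fourier transform of $f$ is negligible unless $|u|\lessapprox T/b$ and $|w|\lessapprox T^2b/R$. Integrating by parts in $r$ alone shows that it is also negligible unless some unit vector $\omega$ satisfies
$$|\omega\cdot x|\lessapprox1/b,\qquad|\omega\cdot w|\lessapprox T/R .$$
These conditions force $|\det(x,w)|\lessapprox T^2/R$. The piece is thus concentrated on a set of volume
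$$\lessapprox\frac Tb\int_{|x|\lessapprox T}\frac{T^2b}R\cdot\frac{T^2}{R|x|}\,dx\lessapprox\frac{T^6}{R^2}.$$
By (3.2) and Cauchy–Schwarz, its $L^1(\mathcal B)$ norm is $\lessapprox T^3b^{1/2}\lessapprox T^3$. This proves Theorem 1. ∎

## 4. Lower bounds in step two

Give $\mathfrak{so}(m)$ the inner product $\langle\mu,z\rangle=-\frac12\operatorname{tr}(\mu z)$. Every two-step Carnot group with a sub-Laplacian has the form $\mathbb R^m\times W$, where $W\subset\mathfrak{so}(m)$ and $\langle\mu,[x,\tilde x]\rangle=\mu x\cdot\tilde x$. The free group corresponds to $W=\mathfrak{so}(m)$.

The Fourier transform in $z\in W$ turns $L$ into $L_\mu=(-i\nabla+\frac12\mu x)^2$, and $K_F$ into $K_F^\mu=F(L_\mu)\delta_0$. Mehler's formula (see [MM16]) states that
$$p_\tau^\mu(x):=e^{-\tau L_\mu}\delta_0(x)=(4\pi\tau)^{-m/2}\prod_a\frac{\tau h_a}{\sinh\tau h_a}\,\exp\Big(-\tfrac14\,x\cdot H\coth(\tau H)\,x\Big). \tag{4.1}$$
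Here $H=i\mu$, and the $h_a$ are its positive eigenvalues, the *frequencies* of $\mu$.

For a subspace $E\subset\mathbb R^m$, we regard $\mathfrak{so}(E)$ as a subspace of $\mathfrak{so}(m)$. Assume:

> **(H)** Some nonzero $A_0\in W$ has a kernel $E_0\neq0$ such that $W+\mathfrak{so}(E_0^\perp)=\mathfrak{so}(m)$.

Put $p=\dim E_0$ and $q=m-p=2j$. On $E_0^\perp$, the eigenvalues of $L_{A_0}$ are the Landau levels $\sum_{a\le j}(2\ell_a+1)h_a$, with integers $\ell_a\ge0$.

Fix one such level. We take $\ell=0$, unless the $h_a$ are linearly independent over $\mathbb Q$, in which case any $\ell$ is allowed. The chosen level differs from all the others. Using the $j$ largest frequencies, it extends to a smooth function $e(\mu)$ near $A_0$ in $\mathfrak{so}(m)$.

**Proposition 4.** Assume (H). Let $r$ be the rank at $A_0$ of the Hessian of $\sqrt e$ restricted to $W\cap\mathfrak{so}(E_0^\perp)$. Then
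$$\varsigma_w\ge pq+\frac{p(p+1)}4+\frac r2 .$$

*Proof.* Scale $A_0$ so that $e(A_0)=1$. For $\mu$ near $A_0$, let $P(\mu)$ be the spectral projection for the $p$ eigenvalues near zero, and put $B(\mu)=\mu P(\mu)$. Both are smooth in $\mu$.

**Step 1: asymptotics of the kernel.** For $s$ near $1/2$ and $B\in\mathfrak{so}(m)$ with $\|B\|\le1$, set
$$g(s,B,y)=\tfrac14\,y\cdot(iB)\cot(isB)\,y .$$
For $e$ near $1$ and $y$ small, let $\phi(e,B,y)$ be the critical value near $s=1/2$ of
$$\frac1{4s}+se-g(s,B,y). \tag{4.2}$$
Then
$$\phi=\sqrt e-g\big(1/(2\sqrt e),B,y\big)+O(|y|^4), \tag{4.3}$$
and this expansion can be differentiated in $(e,B)$.

Choose $\chi\ge0$ with small support and $\chi(1)>0$. Let $x=Ty$ and $x'=(1-P(\mu))x$. We claim that if $\mu$ is near $A_0$, $\|TB(\mu)\|\le1$, and $|y|$, $|x'|$ are small, then
$$K_T^\mu(x)=C\,T^{-p/2}e^{i\Phi(\mu)}\big(a+O(T^{-1})\big),\qquad\Phi(\mu)=T\phi\big(e(\mu),TB(\mu),y\big). \tag{4.4}$$
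Here $C\ne0$ is constant and $a\approx1$ is positive.

To prove this, apply stationary phase to $\hat F_T$. Up to a negligible Schwartz function,
$$F_T(\sigma)=T^{1/2}\int a_T(s)e^{iT/(4s)}e^{iTs\sigma}ds .$$
The amplitude $a_T$ is supported near $1/2$ and equals $C's^{-3/2}\chi(1/(4s^2))+O(T^{-1})$ in $C^\infty$.

Expand in Landau levels in the variable $x'$; only boundedly many contribute. On the range of $P(\mu)$, use (4.1) with $\tau=-iTs$. This is legitimate since $s\|TB(\mu)\|<\pi$. Each level gives an integral in $s$ with phase $T$ times (4.2). Here we have replaced $P(\mu)y$ by $y$, which changes the exponent by $O(|x'|^2/T)$.

The levels other than $e(\mu)$ have no critical point on $\operatorname{supp}a_T$, so they are negligible. The projection kernel of the level $e(\mu)$ is a product of Laguerre functions, positive and bounded below near $x'=0$. Stationary phase in $s$ now gives (4.4).

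**Step 2: a nondegenerate base point.** Choose $B_0\in\mathfrak{so}(E_0)$ with $\|B_0\|<1$ and with a cyclic vector $y_0\in E_0$. Then $B\mapsto g(1/2,B,y_0)$ has definite Hessian on $\mathfrak{so}(E_0)$ at $B_0$ (compare [MM16]).

Indeed, put $X=iB_0/2$ and $R_k=(1-X/k\pi)^{-1}>0$. We have $X\cot X=1+\sum_{k\ne0}(1-R_k)$, summed symmetrically. So the second derivative of $\langle X\cot X\,y_0,y_0\rangle$ in a Hermitian direction $Z$ is
$$-2\sum_{k\ne0}(k\pi)^{-2}\langle R_kZR_ky_0,ZR_ky_0\rangle .$$
This is negative for $Z\ne0$, because the vectors $R_ky_0$ span $E_0\otimes\mathbb C$.

By (H), $W_E=W\cap\mathfrak{so}(E^\perp)$ depends smoothly on $E$ near $E_0$. Choose smoothly varying $r$-dimensional affine subspaces $S_E\subset W_E$ such that $A_0\in S_{E_0}$ and $\sqrt e|_{S_{E_0}}$ has nondegenerate Hessian at $A_0$.

Scale $y_0$ to be small. By (4.3), the function $\phi(e(A),B,y_0)$ then has nondegenerate Hessian at $(A_0,B_0)$, both on $S_{E_0}\times\mathfrak{so}(E_0)$ and in $B$ alone. In particular, its gradient in $B$ is locally an open map into $\mathfrak{so}(E_0)$. After perturbing $B_0$, we may therefore assume that this gradient $\zeta_0$ at $(A_0,B_0)$ satisfies the generic condition
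$$\zeta_0E_0+\mathbb Ry_0=E_0. \tag{4.5}$$

Let $\pi_W$ be the orthogonal projection onto $W$. We claim that
$$\{(E,\zeta):y\in E,\ \zeta\in\mathfrak{so}(E)\}\longrightarrow W,\qquad(E,\zeta)\longmapsto\pi_W\zeta \tag{4.6}$$
is bi-Lipschitz onto its image near $(E_0,\zeta_0)$, uniformly for $y$ near $y_0$.

It suffices to check that the differential is injective at the base point. A tangent vector changes $\zeta_0$ by $[\Theta,\zeta_0]+\zeta'$. Here $\zeta'\in\mathfrak{so}(E_0)$, and $\Theta\in\mathfrak{so}(m)$ is off-diagonal for $E_0\oplus E_0^\perp$ with $\Theta y_0=0$. This change is orthogonal to $\mathfrak{so}(E_0^\perp)$, and $\pi_W$ is injective on that orthogonal complement by (H). If the change vanishes, then $\zeta'=0$ and $\Theta\zeta_0=0$. By (4.5), $\Theta=0$, which proves the claim.

**Step 3: wave packets.** Fix $y$ near $y_0$ and put $x=Ty$. Take $E\ni y$ near $E_0$, then $A\in S_E$ near $A_0$ and $B\in\mathfrak{so}(E)$ near $B_0$.

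By (H) there are uniformly bounded linear maps $\iota_E:\mathfrak{so}(E)\to W$ with $\iota_EB-B\in\mathfrak{so}(E^\perp)$. Put $\mu_*=A+T^{-1}\iota_EB$. Then $P(\mu_*)$ is the projection $P_E$ onto $E$, and $TB(\mu_*)=B$. For a small constant $\eta$, let
$$\mathcal P_E=\{\delta\in W:\ \|\delta\|\le\eta T^{-1/2},\ \ \|\delta P_E\|\le\eta T^{-1},\ \ \|P_E\delta P_E\|\le\eta T^{-3/2}\}.$$

Let $\mu=\mu_*+\delta$ with $\delta\in\mathcal P_E$. The block-diagonal part of $\delta$ does not change $P$. The off-diagonal part is $O(\eta/T)$, and in its direction the derivative of $B(\mu)=P\mu P$ is $dP\cdot B(\mu)+B(\mu)\cdot dP$, where $B(\mu)=O(1/T)$. Hence
$$x'=O(\eta),\qquad TB(\mu)=B+TP_E\delta P_E+O(\eta/T),\qquad e(\mu)=e(\mu_*)+\langle\nabla e(A),\delta\rangle+O(\eta/T).$$
Taylor's formula gives
$$\Phi(\mu_*+\delta)=\Phi(\mu_*)+\langle z_*,\delta\rangle+O(\eta),\qquad z_*=\pi_W\big(T\,\partial_e\phi\,\nabla e(A)+T^2\zeta\big). \tag{4.7}$$
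Here $\zeta\in\mathfrak{so}(E)$ is the gradient of $\phi$ along $\mathfrak{so}(E)$, and derivatives of $\phi$ are taken at $(e(A),B,y)$.

Average $K_T^{\mu_*+\delta}(x)e^{-i\langle z_*,\delta\rangle}$ against a nonnegative bump function of integral one adapted to $\mathcal P_E$. By (4.4) and (4.7), the result has modulus $\gtrsim T^{-p/2}$. Define
$$U=\{z\in W:\ |\langle z-z_*,\delta\rangle|\le T^\varepsilon\text{ for all }\delta\in\mathcal P_E\}.$$
The Fourier transform of the bump function decays rapidly, so
$$T^{-p/2}\lesssim\int_U|K_T(x,-z)|\,dz+T^{-N}\|K_T(x,\cdot)\|_1. \tag{4.8}$$

**Step 4: counting.** The subspaces $E\ni y$ form a manifold of dimension $(p-1)q$. Let $E$ run through a maximal $T^{-1}$-separated set. For each $E$, let $(A,B)$ run through a maximal $T^{-1/2}$-separated set. This gives
$$\approx T^{(p-1)q+r/2+p(p-1)/4}$$
packets. We claim that each $z$ lies in $\lessapprox1$ of the sets $U$.

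Suppose $z\in U$. Testing against the $\delta\in W$ with $P_E\delta P_E=0$ gives
$$z/T^2=\pi_W\tilde\zeta+O(T^{\varepsilon-1})$$
for some $\tilde\zeta\in\mathfrak{so}(E)$. Since $|z-z_*|\lesssim T^{3/2+\varepsilon}$, we have $\tilde\zeta=\zeta+o(1)$. By (4.6), $z$ determines $E$ up to $O(T^{\varepsilon-1})$.

Now fix $E$, and test against $\delta\in W_E$ and against $\delta\in\iota_E\mathfrak{so}(E)$. This shows that $z$ determines the gradient of $\phi(e(A),B,y)$ on $S_E\times\mathfrak{so}(E)$ up to $O(T^{\varepsilon-1/2})$. By Step 2, it determines $(A,B)$ to the same accuracy. This proves the claim.

Summing (4.8) over the packets, we obtain
$$\|K_T(x,\cdot)\|_1\gtrapprox T^{-p/2+(p-1)q+r/2+p(p-1)/4}.$$
The admissible $x$ fill a set of volume $\approx T^{p+q}$. Integration in $x$ proves the proposition. ∎

### The lower bound in Theorem 2

For $W=\mathfrak{so}(m)$, choose $A_0$ of rank $2j$ with rationally independent frequencies, and choose distinct $\ell_a$. Then (H) holds, and $\nabla\sqrt e(A_0)$ is a regular element of $\mathfrak{so}(2j)$.

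By equivariance, the range of the Hessian contains the tangent space to the adjoint orbit of this element, of dimension $2j^2-2j$. By homogeneity it also contains the element itself, which is orthogonal to the orbit. So $r\ge2j^2-2j+1$. Since $d=p(p+1)/2+pq+2j^2+j$, Proposition 4 gives
$$2\varsigma_w\ge d+pq-3j+1=d+1+j(2m-4j-3).$$

### Proof of Theorem 3

The codimension of $\mathfrak{so}(m-p)$ in $\mathfrak{so}(m)$ is $k_p=p(m-p)+p(p-1)/2$. Choose the largest $p\in[1,m-2]$ such that $m-p$ is even and $k_p<k$. It exists because $k\ge2m$. Fix a subspace $E_0$ of dimension $p$.

For $W$ in a nonempty Zariski-open set, $W$ is transversal to $\mathfrak{so}(E_0^\perp)$, and the Pfaffian of $\mathfrak{so}(E_0^\perp)$ does not vanish identically on their intersection. This is (H). Read as a condition on skew bilinear forms, (H) does not depend on the inner product on $\mathbb R^m$. So it holds for every sub-Laplacian on the group.

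Maximality of $p$ gives $k\le k_{p+2}\le k_p+2m$. Also $p(m-1)/2\le k_p<k$. By Proposition 4,
$$\varsigma_w\ge k_p-\frac{p^2}4\ge k-2m-\frac{k^2}{(m-1)^2}.$$
Since $Q/2=k+m/2$, the theorem follows. ∎

## 5. The upper bound on free two-step groups

For $m=3$, the bound $\varsigma\le3$ is proved in [MM13]. From now on let $m\ge4$, $n=\lfloor m/2\rfloor$, $j=\lfloor m/4\rfloor$, and
$$2s_0=d+j(2m-4j-3).$$
Fix $\psi\in C_c^\infty(\{\|\mu\|<1\})$ equal to one for $\|\mu\|\le1/2$.

**Proposition 5.** Let $\tau=1-it$ with $t$ real, and let $T=|\tau|$. The inverse Fourier transform in $\mu$ of $\psi(\mu)p_\tau^\mu(x)$ has $L^1(N_{m,2})$ norm $\lessapprox T^{s_0}$.

This completes the proof of Theorem 2. Indeed, let $F$ be supported in a compact subinterval of $(0,1/2)$. Since $L_\mu\ge\|\mu\|$, we have $K_F^\mu=\psi(\mu)K_F^\mu$. With $G=e^\sigma F$, Fourier inversion gives
$$\|K_F\|_1\lesssim\int|\hat G(t)|(1+|t|)^{s_0+\varepsilon}dt\lesssim\|F\|_{H^s}\qquad(s>s_0+\tfrac12+\varepsilon).$$
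By (F3), $\varsigma\le s_0+1/2$.

To prove the proposition we may assume that $T$ is large. We split the kernel according to the sizes of the frequencies of $\mu$ and of the gaps between them. For each part we estimate its $L^2$ norm and the volume of the set where it concentrates.

### 5.1. Adapted norms

Fix $\mu$ with $\|\mu\|\le2$. Let $v_a$ be an orthonormal eigenbasis of $H=i\mu$, indexed by $a=\pm1,\dots,\pm n$, and also by $a=0$ if $m$ is odd. Arrange that $v_{-a}=\bar v_a$ and that the eigenvalues satisfy $h_1\ge\dots\ge h_n\ge0$. Matrix entries refer to this basis. Define
$$\rho_a=|h_a|+T^{-1},\qquad d_{ab}=|h_a-h_b|+T^{-1},\qquad g_a=\min_{b\ne a}d_{ab},\qquad D=\operatorname{diag}(\rho_a).$$
Writing $\rho_+=\max(\rho_a,\rho_b)$ and $\rho_-=\min(\rho_a,\rho_b)$, put
$$\bar w_{ab}=\Big(\frac T{\rho_a\rho_bd_{ab}}\Big)^{1/2},\qquad\theta_{ab}=\Big(\frac{\rho_-}{\rho_+Td_{ab}}\Big)^{1/2}.$$
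Set $w_{ab}=\bar w_{ab}$ for $a\ne b$, and $w_{aa}=1/(\rho_ag_a)$. Note that $w_{aa}\le\bar w_{aa}=T/\rho_a$. The norms
$$N(\delta)=\max w_{ab}|\delta_{ab}|,\qquad N^*(z)=\max|z_{ab}|/w_{ab}$$
are dual up to constants under the trace pairing, both on all matrices and on skew-symmetric ones.

We have $\rho_+\le\rho_-+d_{ab}\le2T\rho_-d_{ab}$. So for $a\neq b$,
$$\theta_{ab}\lesssim\frac{\rho_-}{\rho_+},\qquad\theta_{ab}w_{ab}=\frac1{\rho_+d_{ab}},\qquad\frac{w_{ab}}{\theta_{ab}}=\frac T{\rho_-}. \tag{5.1}$$

**Lemma 6.** Suppose $|\Theta_{ab}|\le\theta_{ab}$ and $|z_{ab}|\le\bar w_{ab}$ for all $a,b$. Then $\|D\Theta D^{-1}\|\lesssim1$ and $N^*([\Theta,z])\lesssim1$. In particular, $\operatorname{ad}\Theta$ is bounded for $N^*$ and for $N$.

*Proof.* The first bound follows from (5.1). For the off-diagonal entries of the commutator, use
$$\Big(\frac{\theta_{ab}\bar w_{bc}}{\bar w_{ac}}\Big)^2\le\frac{d_{ac}}{Td_{ab}d_{bc}}\le2 .$$
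In the diagonal entry $(a,a)$, the terms with $b=a$ cancel. The others are bounded by $\theta_{ab}w_{ab}\le w_{aa}$. Boundedness for $N$ follows by duality. ∎

Partition the indices into *clusters*, by joining $a$ and $b$ whenever $|h_a-h_b|\le1/T$. Replacing an index by another one in its cluster changes each $w_{ab}$ by a bounded factor. Within a cluster of more than one element, $w_{ab}\approx T/\rho_a$. Let $I$ be the set of $a>0$ that form a cluster on their own. For $a\in I$ we have $h_a\approx\rho_a$ and $g_a\le2\rho_a$.

Below, $\eta>0$ is a small constant depending only on $m$.

**Lemma 7.** For $\delta\in\mathfrak{so}(m,\mathbb C)$ with $N(\delta)<\eta$, one can write
$$H+\delta=e^\Theta(H+\nu)e^{-\Theta}.$$
Here $\Theta,\nu\in\mathfrak{so}(m,\mathbb C)$ are holomorphic in $\delta$, the matrix $\nu$ is block diagonal for the clusters, and
$$N(\nu)\lesssim\eta,\qquad|\Theta_{ab}|\lesssim\eta\rho_+\theta_{ab}\lesssim\eta\rho_-,\qquad|\nu_{aa}-\delta_{aa}|\lesssim\eta\rho_a/T. \tag{5.2}$$
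If $\delta$ is Hermitian, then $\Theta$ is real and $\nu$ is Hermitian.

*Proof.* Any $\delta'\in\mathfrak{so}(m,\mathbb C)$ is uniquely $\nu+[\Theta,H]$ with $\nu$ block diagonal and $\Theta$ block off-diagonal. Moreover
$$|\Theta_{ab}|\le\frac{2N(\delta')}{w_{ab}d_{ab}}=2N(\delta')\rho_+\theta_{ab}.$$
For $N(\delta')\le1$, the exponential series and Lemma 6 give
$$e^\Theta(H+\nu)e^{-\Theta}-H=\delta'+[\Theta,\delta''],\qquad N(\delta'')\lesssim N(\delta').$$
This holomorphic function of $\delta'$ differs from the identity by $O(N(\delta')^2)$ in the norm $N$. It is therefore invertible on a ball of fixed radius. It preserves Hermitian matrices, and so does its inverse. The last bound in (5.2) follows from $1/(w_{ab}^2d_{ab})=\rho_a\rho_b/T$. ∎

For Hermitian $\delta$, Lemma 7 shows that $h_a$ moves by $O(\eta\min(\rho_a,g_a))$. So all the $\rho_a$, $d_{ab}$ and $g_a$ change by bounded factors. The eigenbasis changes by unitary maps within clusters, followed by $e^\Theta$. By Lemma 6, the norms $N$ attached to $H$ and to $H+\delta$ are comparable.

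Thus $N=N_\mu$ is a slowly varying metric. By [Hö, §1.4], there are $O(T^C)$ points $\mu_\iota$ with $\|\mu_\iota\|\le1$, and functions $\varphi_\iota\ge0$, with the following properties:

- $\sum\varphi_\iota\le1$, with equality for $\|\mu\|\le1$;
- $\varphi_\iota$ is supported where $N_{\mu_\iota}(\mu-\mu_\iota)\le\eta/2$;
- the derivatives of $\varphi_\iota$ of each order are bounded uniformly with respect to $N_{\mu_\iota}$.

Multiplication by $\psi(\mu)$ is bounded on $L^1(N_{m,2})$. So it suffices to prove Proposition 5 with $\sum\varphi_\iota$ in place of $\psi$.

### 5.2. The kernel on one cell

In this subsection $\gamma$ denotes small positive constants.

**Lemma 8.** If $\mu'\in\mathfrak{so}(m)$ and $\delta=i(\mu'-\mu)$ satisfies $N(\delta)<\eta$, then
$$p_\tau^{\mu'}(x)=\sum_{\ell\in\mathbb Z_{\ge0}^I}\exp\Big(it\sum_{a\in I}(2\ell_a+1)\delta_{aa}\Big)f_\ell(\delta,x).$$
Each $f_\ell$ extends holomorphically to the complex ball $N(\delta)<\eta$, where
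$$|f_\ell(\delta,x)|\lesssim\exp\Big(-\gamma|Dx|^2-\gamma\sum_{a\in I}\ell_a\rho_a\Big).$$

*Proof.* By Lemma 7 and orthogonal invariance, $p_\tau^{\mu'}(x)$ is the expression (4.1) evaluated at $H+\nu$ and $\xi=e^{-\Theta}x$. It factors over the real subspaces associated with the sets $\mathcal C\cup-\mathcal C$, where $\mathcal C$ is a cluster. On each of these blocks, all $\rho_a$ are comparable to a single number $\rho$. We bound each factor, for complex $\nu$ and $\xi$, in terms of
$$\mathcal G(\xi)=\exp\big(-\gamma\rho^2|\operatorname{Re}\xi|^2+C|\operatorname{Im}\xi|^2\big).$$

We use the following elementary fact. Let $S_0,S$ be complex symmetric matrices and $\alpha=\operatorname{Re}S_0$. Suppose that, for real $u$ and complex $\xi$,
$$\rho^2|u|^2+|(\operatorname{Im}S_0)u|^2\lesssim u\cdot\alpha u\lesssim|u|^2,\qquad|\xi\cdot(S-S_0)\xi|\lesssim\eta|\alpha^{1/2}\xi|^2. \tag{5.3}$$
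Then $|e^{-\xi\cdot S\xi/4}|\le\mathcal G(\xi)$. This follows by expanding $\xi$ into real and imaginary parts and applying Cauchy–Schwarz to the cross term.

*The blocks $\{a,-a\}$ with $a\in I$.* Put $h=h_a+\nu_{aa}$, so that $|h-h_a|\lesssim\eta h_a^2$. For real $h$, the factor is
$$\sum_{\ell\ge0}e^{-(2\ell+1)\tau h}\Lambda_\ell(h,\xi),$$
where the functions $\Lambda_\ell$ are defined by
$$\sum_{\ell\ge0}\Lambda_\ell(h,\xi)\omega^\ell=\frac h{2\pi(1-\omega)}\exp\Big(-\frac h4\,\frac{1+\omega}{1-\omega}\,\xi\cdot\xi\Big).$$
On the circle $|\omega|=e^{-h_a}$, the scalar $S_0=h_a\frac{1+\omega}{1-\omega}$ has real part $\approx h_a^2/|1-\omega|^2$. So (5.3) holds with $S=h\frac{1+\omega}{1-\omega}$. Cauchy's estimate gives $|\Lambda_\ell|\lesssim e^{\ell h_a}\mathcal G(\xi)$, also for complex $h$.

After extracting $e^{it(2\ell+1)\delta_{aa}}$, the remaining exponential is $e^{-(2\ell+1)(\tau h+it\delta_{aa})}$. By (5.2),
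$$\operatorname{Re}(\tau h+it\delta_{aa})=h_a+O(\eta h_a)\ge\tfrac34h_a .$$
So the $\ell$-th term is $O(e^{-\ell h_a/2}\mathcal G(\xi))$.

*The other blocks.* Here $\|\nu\|\lesssim\eta\rho/T$. Each eigenvalue $\zeta$ of $H+\nu$ is within $\|\nu\|$ of an eigenvalue of $H$. So either $|\tau\zeta|\le2$ or $|\operatorname{Re}\tau\zeta|\gtrsim|\zeta|$. In both cases $|\zeta/\sinh\tau\zeta|\lesssim1$. Thus the prefactor in (4.1) is holomorphic and bounded.

Let $\kappa(\zeta)=\zeta\coth\tau\zeta$. We check (5.3) for $S_0=\kappa(H)$ and $S=\kappa(H+\nu)$. For bounded real $h$,
$$\alpha(h):=\operatorname{Re}\kappa(h)=\frac{h\sinh2h}{2|\sinh\tau h|^2}\gtrsim|\kappa(h)|^2+(|h|+T^{-1})^2 .$$
This gives the first part of (5.3). For the second part, put $\omega_k=i\pi k/\tau$ and use
$$\kappa(\zeta)=\frac1\tau\Big(1+\sum_{k\ge1}\frac{2\zeta^2}{\zeta^2-\omega_k^2}\Big),\qquad\alpha(h)=\sum_{k\in\mathbb Z}\frac{h^2}{|\tau h-i\pi k|^2}.$$
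For $k\ne0$ we have $|\tau h-i\pi k|\ge|h|$. If $|h|\le1/T$, we also have $|\tau h-i\pi k|\ge\pi|k|-1$. Hence $R_k=(H-\omega_k)^{-1}$ satisfies, on our block,
$$\|R_k\|\lesssim T/\rho,\qquad\rho^2T^{-2}\sum_{k\ne0}|R_k\xi|^2\lesssim|\alpha^{1/2}\xi|^2. \tag{5.4}$$

Fix a large constant $C_1$. The poles with $|\omega_k|\le C_1\rho$ contribute to $S-S_0$ the terms
$$-\tau^{-1}\omega_kR_k\nu(1+R_k\nu)^{-1}R_k .$$
Since $R_k^{\mathsf T}=-R_{-k}$, (5.4) bounds their total contribution to $|\xi\cdot(S-S_0)\xi|$ by $O(\eta|\alpha^{1/2}\xi|^2)$.

The rest of the series is holomorphic and $O(\rho)$ on the disc $|\zeta|\le C_1\rho/2$. Its contribution to $S-S_0$ therefore has norm $O(\|\nu\|)=O(\eta\rho^2)$. So (5.3) holds, and the factor is $O(\mathcal G(\xi))$.

Finally, (5.2) gives $|\xi-x|\lesssim\eta|Dx|$. For small $\eta$, the product of the functions $\mathcal G$ over all blocks is thus at most $e^{-\gamma|Dx|^2}$. ∎

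Let $k_\iota(x,z)$ be the inverse Fourier transform of $\varphi_\iota(\mu)p_\tau^\mu(x)$. Apply Lemma 8 at $\mu_\iota$, use Cauchy's estimates, and integrate by parts. We find that $k_\iota$ is negligible in $L^1$ outside the set described, in the eigenbasis of $\mu_\iota$, by
$$|Dx|\lessapprox1,\qquad|z_{ab}|\lessapprox\bar w_{ab}\ \ (\text{all }a,b),\qquad\operatorname{dist}(iz_{aa},t\mathbb Z)\lessapprox w_{aa}\ \ (1\le a\le n). \tag{5.5}$$
The last condition comes from the discreteness of the Landau levels.

### 5.3. Summing the cells

Group the cells into $O((\log T)^C)$ *types*, according to the dyadic sizes of all $\rho_a$ and $d_{ab}$ at $\mu_\iota$. Fix a type and let $k$ be the sum of its $k_\iota$. Put $r_a=T\rho_a$, so that $1\le r_a\lesssim T$, and let $d_2=m(m-1)/2$.

**Volume.** The function $k$ is negligible outside the orbit $O(m)\cdot\Sigma$, where $\Sigma$ is a single set of the form (5.5). Let
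$$\mathcal U=\exp\{\Theta\in\mathfrak{so}(m):|\Theta_{ab}|\le\eta\theta_{ab}\}.$$
By Lemma 6, $\mathcal U\cdot\Sigma$ lies in a set $\Sigma'$ of the form (5.5) with larger constants. So each point of $O(m)\cdot\Sigma$ is moved into $\Sigma'$ by a set of orthogonal maps of Haar measure at least $|\mathcal U|$. By Fubini's theorem,
$$|O(m)\cdot\Sigma|\le|\Sigma'|/|\mathcal U|.$$
Up to powers of $T^\varepsilon$, the factors in this ratio are as follows.

- The variable $x$ contributes $T^m\prod_{a=1}^nr_a^{-2}$.
- Each off-diagonal real coordinate of $z$ contributes $w_{ab}/\theta_{ab}=T/\rho_-$. For $1\le a<b\le n$ there are four such coordinates, each contributing $T^2/r_b$. If $m$ is odd there are $2n$ more, each contributing $T^2$.
- The coordinate $iz_{aa}$ contributes at most $(T^2/r_a)\min\big(1,1/(r_ag_a)\big)$.

We use the second entry of the minimum only for $a\le j$. Since $1/(r_ag_a)=(T/r_a^2)(\rho_a/g_a)$, we get
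$$|O(m)\cdot\Sigma|\lessapprox T^{m+2d_2}\prod_{a=1}^nr_a^{1-4a}\prod_{a=1}^j\frac T{r_a^2}\,\frac{\rho_a}{g_a}. \tag{5.6}$$

**$L^2$ norm.** We have $\int|p_\tau^\mu|^2dx=p_2^\mu(0)\lesssim1$. So $\|k\|_2^2$ is controlled by the measure of the union of the cells of the given type. In Weyl's integration formula on $\mathfrak{so}(m)$, the density is $\prod_{1\le a<b\le n}(h_a^2-h_b^2)^2$, multiplied by $\prod_{a=1}^nh_a^2$ if $m$ is odd. Hence
$$\|k\|_2^2\lesssim T^{-d_2}\prod_{a=1}^nr_a^{2(m-2a)+1}\prod_{a=1}^{n-1}\Big(\frac{d_{a,a+1}}{\rho_a}\Big)^2. \tag{5.7}$$

**Conclusion.** For $1\le a\le j<n$, the number $g_a$ is either $d_{a,a+1}$ or $d_{a-1,a}$, the latter only when $a\ge2$. Each consecutive gap is used at most twice. Also $\rho_a\le\rho_{a-1}$ and $d_{a,a+1}\le\rho_a$. So the last product in (5.7) absorbs $\prod_{a\le j}\rho_a/g_a$ in (5.6). By Cauchy–Schwarz, up to a negligible error,
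$$\|k\|_1^2\lessapprox T^d\prod_{a=1}^jT\,r_a^{2m-8a}\prod_{a=j+1}^nr_a^{2m-8a+2}.$$
Since $j=\lfloor m/4\rfloor$, the exponents in the first product are nonnegative and those in the second are nonpositive. Using $1\le r_a\lesssim T$, we conclude that
$$\|k\|_1^2\lessapprox T^{\,d+\sum_{a=1}^j(2m-8a+1)}=T^{\,d+j(2m-4j-3)}=T^{2s_0}.$$
Summing over the types proves Proposition 5, and with it Theorem 2. ∎

## References

- [C] M. Christ, *$L^p$ bounds for spectral multipliers on nilpotent groups*, Trans. Amer. Math. Soc. 328 (1991).
- [CL] Y. Colin de Verdière, C. Letrouit, *Propagation of well-prepared states along Martinet singular geodesics*, J. Spectr. Theory 12 (2022).
- [HY] Z. Han, Z. Yang, *A sharp spectral multiplier theorem on the Engel group*, arXiv:2610.08976.
- [Heb] W. Hebisch, *Multiplier theorem on generalized Heisenberg groups*, Colloq. Math. 65 (1993).
- [Hel] B. Helffer, *The Montgomery model revisited*, Colloq. Math. 118 (2010).
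- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- [Hu] A. Hulanicki, *A functional calculus for Rockland operators on nilpotent Lie groups*, Studia Math. 78 (1984).
- [L] C. Letrouit, *Propagation of singularities for subelliptic wave equations*, arXiv:2106.07216.
- [M12] A. Martini, *Analysis of joint spectral multipliers on Lie groups of polynomial growth*, Ann. Inst. Fourier 62 (2012).
- [M15] A. Martini, *Spectral multipliers on Heisenberg–Reiter and related groups*, Ann. Mat. Pura Appl. 194 (2015).
- [MM13] A. Martini, D. Müller, *$L^p$ spectral multipliers on the free group $N_{3,2}$*, Studia Math. 217 (2013).
- [MM14] A. Martini, D. Müller, *Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups*, Proc. Lond. Math. Soc. 109 (2014).
- [MM16] A. Martini, D. Müller, *Spectral multipliers on 2-step groups: topological versus homogeneous dimension*, Geom. Funct. Anal. 26 (2016).
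- [MM24] A. Martini, D. Müller, *An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of Métivier groups*, arXiv:2406.04315.
- [MMN] A. Martini, D. Müller, S. Nicolussi Golo, *Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type*, J. Eur. Math. Soc. 25 (2023).
- [MaMe] G. Mauceri, S. Meda, *Vector-valued multipliers on stratified groups*, Rev. Mat. Iberoam. 6 (1990).
- [Me] R. Melrose, *Propagation for the wave group of a positive subelliptic second-order differential operator*, in Hyperbolic Equations and Related Topics, Academic Press, 1986.
- [MSe] D. Müller, A. Seeger, *Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type*, Anal. PDE 8 (2015).
- [MS94] D. Müller, E. M. Stein, *On spectral multipliers for Heisenberg and related groups*, J. Math. Pures Appl. 73 (1994).
- [MS99] D. Müller, E. M. Stein, *$L^p$-estimates for the wave equation on the Heisenberg group*, Rev. Mat. Iberoam. 15 (1999).
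- [SSS] A. Seeger, C. D. Sogge, E. M. Stein, *Regularity properties of Fourier integral operators*, Ann. of Math. 134 (1991).
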